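\documentclass[twoside,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\T{\mathbb T}
\newcommand\ii{\mathrm i}
\newcommand\ee{\mathrm e}
\newcommand\eps\varepsilon
\newcommand\A{\mathcal A}
\newcommand\Dc{\mathcal D}
\newcommand\Ec{\mathcal E}
\newcommand\Gc{\mathcal G}
\newcommand\Hc{\mathcal H}
\newcommand\Lc{\mathcal L}
\newcommand\Rc{\mathcal R}
\newcommand\Sc{\mathcal S}
\newcommand\Tc{\mathcal T}
\newcommand\Y{\mathcal Y}
\newcommand\Zc{\mathcal Z}
\newcommand\Ord{\mathcal O}
\newcommand\scprod[2]{\langle#1,#2\rangle}
\newcommand\dist{\operatorname{dist}}
\newcommand\im{\operatorname{Im}}
\newcommand\id{\mathrm{id}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Doubly exponential escape times from KAM tori\\
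  in real-analytic Hamiltonian systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An orbit starting at distance $r$ from a Diophantine invariant torus of a
real-analytic quasi-convex Hamiltonian needs at least a doubly exponentially
long time to reach distance $2r$. We prove that this bound of Morbidelli and
Giorgilli is sharp for generic analytic Hamiltonians, with any number $n\ge3$
of degrees of freedom and any Diophantine frequency vector. Along a sequence
of radii, the double logarithm of the escape time is comparable to the lowest
order of a resonance at distance $r$ from the torus. For cubic frequencies
this order is about $r^{-1/3}$. The escaping orbits follow a chain of whiskered
tori with fast frequencies. We close the gaps in the chain by analytic
counterterms made of Gaussian wave packets, and we obtain a lower bound for the
splitting of separatrices along the whole chain.
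\end{abstract}

\section{Introduction}

\subsection{Background and objectives}

Near a simple resonance of strength $\eta$, an analytic nearly-integrable
Hamiltonian has whiskered tori whose separatrices split by an amount
exponentially small in $\eta$. The size of the splitting depends on the
arithmetic of the frequencies \cite{DGJS,LMS}. For quadratic and cubic
frequencies, Delshams, Gonchenko and Guti\'errez \cite{DGG14,DGG20} described
it in terms of the \emph{primary resonances}, the integer vectors that come
closest to equality in the Diophantine condition. A main motivation for such
estimates is Arnold's mechanism of instability \cite{Arnold}. Lower bounds for
the splitting should produce orbits that drift, and should show that the known
stability times, with their dependence on arithmetic, are the true ones.

The longest of these stability times is found near a KAM torus. Morbidelli and
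Giorgilli \cite{MG} proved that, if the torus is Diophantine with exponent
$\tau$ and the Hamiltonian is analytic and quasi-convex, then orbits starting
at distance $r$ stay within distance $2r$ for a time
\begin{equation}\label{eq:MG}
  \exp\exp\big(c\,r^{-1/(\tau+1)}\big).
\end{equation}
Bounemoura, Fayad and Niederman \cite{BFN} extended this to generic tori without
convexity; see \cite{FK} for a survey of the surrounding questions. Fayad and
Sauzin \cite{FS} showed by examples that doubly exponential stability is
optimal in Gevrey classes. Their construction uses compactly supported
functions. To our knowledge, no analytic quasi-convex example was known.

The other results on instability do not decide the question. The unstable KAM
tori of \cite{GK,ZC} belong to systems that are not analytic, and the unstable
analytic tori of \cite{FF} have degenerate normal forms. Unstable analytic
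elliptic equilibria are obtained in \cite{FPSS} by perturbing locally integrable
systems. Arnold diffusion is generic, in a suitable sense, for smooth convex
systems \cite{BKZ}, and for analytic systems in which hyperbolicity is present
from the start \cite{GT,CL}. The analytic examples with nearly optimal
diffusion times \cite{LM,Zhang} are special perturbations of an exactly
integrable system.

This last point is the main obstacle. To study a fixed torus one must create
drift along infinitely many resonances, closer and closer to it. The terms
introduced for one resonance destroy the integrability near all later ones. The
remainder they leave is exponentially small, whereas the splitting is
\emph{doubly} exponentially small. So the chain of whiskered tori has gaps far
wider than the splitting (the large gap problem of \cite{DLS}), and the
splitting itself cannot be computed.

Our objective is to prove that (\ref{eq:MG}) is sharp for generic analytic
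Hamiltonians, for every Diophantine frequency vector. The new step is to close
the gaps, up to a doubly exponentially small error, by a counterterm that is
small on a \emph{fixed} complex domain. The counterterm has to be prescribed in
normal form coordinates, which exist only on a thin neighbourhood of the
resonance. We build it from Gaussian wave packets, for which an affine
approximation of these coordinates is enough. We then obtain a lower bound for
the splitting by excluding a small set of values of finitely many parameters.

Several ingredients come from elsewhere. Counterterms go back to Moser
\cite{Moser}, and were used by Corsi and Kaloshin \cite{CK} to preserve a
continuum of invariant tori. Wave packets are a standard tool for Fourier
integral operators \cite{CF}. High powers of trigonometric functions replace
bump functions in \cite{LM}. The variational construction of the orbit follows
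Mather \cite{Mather} and Bessi \cite{Bessi}, and the idea of perturbing a
barrier function away from the invariant cylinder is that of Cheng and Yan
\cite{CY}.

\subsection{Setup and main result}

Let $n=d+1\ge3$. We use angles $\varphi=(\varphi_0,\dots,\varphi_d)\in\T^n$,
with $\T=\R/2\pi\Z$, and actions $(I_0,I)\in\R\times\R^d$. All vector norms are
Euclidean. Consider
\begin{equation}\label{eq:ham}
  H=I_0+h(I)+f(\varphi,I),\qquad f=\Ord(|I|^m).
\end{equation}
The function $h$ is fixed and real-analytic near $0$, and $\Lambda=D^2h(0)$ is
positive definite. Thus $H$ is quasi-convex. Since $\dot\varphi_0=1$, it can also
be read as a time-periodic system for $(\varphi,I)$, and we usually omit $I_0$.
We write $\omega(I)=(1,\nabla h(I))$. The torus $I=0$ is invariant, and we
assume that its frequency vector $\omega=\omega(0)$ is \emph{Diophantine}:
\begin{equation}\label{eq:dioph}
  |\scprod k\omega|\ge\gamma_*|k|^{-\tau},\qquad k\in\Z^n\setminus\{0\},
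\end{equation}
for some $\gamma_*,\tau>0$. Let $\tau(\omega)$ be the infimum of such exponents.
Near any analytic quasi-convex Diophantine KAM torus, the flow on its energy
level takes the form~(\ref{eq:ham}) after isoenergetic reduction and finitely
many steps of Birkhoff normal form.

Fix $\rho>0$. The perturbation $f$ ranges over the Banach space $\A$ of real
functions
\[
  f=\sum_{l\in\Z^n}\ \sum_{\deg j\ge m}f_{l,j}\,\ee^{\ii\scprod l\varphi}I^j,
  \qquad
  \|f\|=\sum_{l,j}|f_{l,j}|\,\ee^{\rho|l|}\rho^{\deg j}<\infty,
\]
where $\deg j=j_1+\dots+j_d$. Finite sums, which we call \emph{polynomials},
are dense in $\A$. A property is \emph{generic} if it holds on a dense
$G_\delta$ subset of $\A$.

We compare the \emph{escape time} with an arithmetic function:
\begin{align*}
  T_f(r)&=\inf\{t>0:\ \text{some orbit has }|I(0)|<r\text{ and }|I(t)|>2r\},\\
  K(r)&=\min\{|k|:\ k\in\Z^n\setminus\{0\},\ |\scprod k\omega|\le r|k|\}.
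\end{align*}
Thus $K(r)$ is the lowest order of a resonance within distance $r$ of $\omega$.

\begin{theorem}[main result]\label{thm:main}
Let $n\ge3$, let $\omega$ be Diophantine, and let $m\ge m_0$, where $m_0$
depends only on $n$. There is a constant $C_0=C_0(h)\ge2$ with the following
properties.
\begin{itemize}
\item[\rm(a)] For every $f\in\A$ and every sufficiently small $r$,
\[
  T_f(r)\ge\exp\exp\Big(\frac\rho{20n}\,K(C_0r)\Big).
\]
\item[\rm(b)] Let $r_j\to0$ be any sequence along which
$K(r_j/C_0)/K(C_0r_j)$ is bounded; such sequences exist. For generic $f\in\A$
there are infinitely many $j$ with
\[
  T_f(r_j)<\exp\exp\big(31(\rho+1)\,K(r_j/C_0)\big).
\]
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:exp}
For generic $f\in\A$,
\[
  \liminf_{r\to0}\frac{\ln\ln\ln T_f(r)}{\ln(1/r)}=\frac1{\tau(\omega)+1}\,.
\]
If moreover $0<\liminf_{|k|\to\infty}|k|^\tau|\scprod k\omega|<\infty$, then
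for generic $f\in\A$,
\[
  0<\liminf_{r\to0}\ r^{1/(\tau+1)}\ln\ln T_f(r)<\infty.
\]
\end{corollary}

\noindent\textbf{Remarks.}
\begin{enumerate}
\item Part~(a) is the theorem of \cite{MG}, written in terms of $K$. The new
result is~(b). Since $m$ is arbitrarily large, no condition on a finite jet of
the Hamiltonian at the torus can guarantee a longer stability time in the
quasi-convex class.
\item The second formula of the corollary applies, with $\tau=n-1$, when the
components of $\omega$ form a basis of a number field. In particular, for all
cubic vectors, complex or totally real, the generic escape time is
$\exp\exp(r^{-1/3})$ along a sequence of radii, up to a constant factor in the
inner exponent.
\item The factor $2$ in the definition of $T_f$ can be replaced by any
constant greater than $1$, at the cost of changing $C_0$. We do not claim the
upper bound for all small $r$, nor that the orbits leave a fixed neighbourhood
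of the torus.
\end{enumerate}

Part~(b) will follow from Baire's theorem and the next statement.

\begin{proposition}\label{prop:main}
Let $f\in\A$ be a polynomial and let $B\ge1$. If $r$ is small enough and
\begin{equation}\label{eq:regular}
  K:=K(r/C_0)\le B\,K(C_0r),
\end{equation}
there is $\tilde f\in\A$ with $\|\tilde f-f\|\le\ee^{-K}$ and
$T_{\tilde f}(r)<\exp\exp(31(\rho+1)K)$.
\end{proposition}

Section~\ref{sect:arithm} selects a resonant segment and studies the small
divisors on it. Section~\ref{sect:tori} constructs the perturbation and a
continuous family of almost invariant whiskered tori. Section~\ref{sect:split}
bounds their splitting from below and constructs the escaping orbit.

\section{Arithmetic properties of the frequencies}\label{sect:arithm}

\subsection{The function $K$ and the choice of scales}

Dirichlet's theorem gives, for every $X\ge1$, a vector $k\ne0$ with $|k|\le X$
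and $|\scprod k\omega|\le CX^{1-n}$. Together with~(\ref{eq:dioph}) and $n\ge3$,
this yields
\begin{equation}\label{eq:Kbounds}
  (\gamma_*/r)^{1/(\tau+1)}\le K(r)\le Cr^{-1/2}.
\end{equation}
It is also immediate from the definitions that
\begin{equation}\label{eq:Kliminf}
  \liminf_{r\to0}\frac{\ln K(r)}{\ln(1/r)}=\frac1{\tau(\omega)+1}\,.
\end{equation}

Write $k=(k_0,\bar k)\in\Z\times\Z^d$. If $|\scprod k\omega|/|k|$ is small, then
$|\bar k|$ is comparable to $|k|$. Since $\nabla h$ is a local diffeomorphism,
we can fix $C_0\ge2$ such that, for small $r$,
\begin{equation}\label{eq:C0}
  |\omega(I)-\omega|\le C_0r/2\qquad\text{for complex }|I|\le5r,
\end{equation}
and such that $|\scprod k\omega|\le r|k|/C_0$ implies
$\scprod k{\omega(I^*)}=0$ for some real $I^*$ with $|I^*|<r/2$.

\begin{lemma}\label{lm:scales}
Let $0<\delta<1$. For small $r_*$, some $r\in[C_0r_*,r_*^{1-\delta}]$
satisfies~(\ref{eq:regular}) with $B=C_0^{3/\delta}$.
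\end{lemma}

\begin{proof}
The interval contains at least $\delta\ln(1/r_*)/(3\ln C_0)$ of the numbers
$r=C_0^{2i+1}r_*$. The product of the corresponding ratios $K(r/C_0)/K(C_0r)$
telescopes, and is at most $K(r_*)\le1/r_*$.
\end{proof}

\subsection{The resonant segment}\label{sect:segment}

From now on, except in the proofs of Theorem~\ref{thm:main} and
Corollary~\ref{cor:exp}, we fix $f$, $B$, $r$ and $K$ as in
Proposition~\ref{prop:main}. We set
\begin{equation}\label{eq:param}
  \eta=\ee^{-5(\rho+1)K},\qquad Q=\lceil\eta^{-2}\rceil,\qquad
  \mu=\exp(-\eta^{-6}),\qquad L=\lceil\eta^{-7}\rceil.
\end{equation}
Here $\eta$ will be the strength of a pendulum, $\mu$ the size of a coupling
term of degree $Q$, and $L$ an order of truncation. By~(\ref{eq:Kbounds}),
$\eta$ is smaller than any fixed power of $r$.

We use the following conventions. The symbol $o(1)$ refers to $r\to0$ and is
uniform in all other variables. Multiplicative constants $c,C$ are independent
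of $r$. In powers $r^{-C}$ and $K^C$ the exponent depends only on $n$, and in
powers $L^C$ it depends only on $n$ and $\rho$. We write $\eps$ for any quantity
of the form $r^{m-C}$. Only finitely many such exponents occur, and $m_0(n)$ is
chosen so that always $\eps\le r^{10}$.

Let $k$ realize the minimum in $K(r/C_0)$, so that $|k|=K$. By minimality, $k$ is
primitive. Let $I^*$ be as above. For a unit vector $v\in\R^d$ orthogonal to
$\bar k$, define a curve $\gamma^0(s)$ of actions by
\[
  \omega(\gamma^0(s))=\omega_s:=\omega(I^*)+s\,(0,v).
\]
It lies on the resonance: $\scprod k{\omega_s}=0$. Choose a compact interval $S$
on which $r/2\le|\gamma^0(s)|\le3r$, the two extreme values being taken at its
endpoints. For $l\in\Z^n$ we put
\[
  [l]=\dist(l,\R k),\qquad d_l(s)=\scprod l{\omega_s}.
\]
Both depend only on the class of $l$ modulo $\Z k$, and $[l]=0$ only for
$l\in\Z k$. Each class has a representative with
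\begin{equation}\label{eq:repr}
  |\scprod lk|\le K^2/2,\qquad\text{and hence}\qquad|l|\le[l]+K/2.
\end{equation}

\begin{lemma}\label{lm:divisors}
Let $\kappa=1/(5B^2)$. The vector $v$ can be chosen so that:
\begin{itemize}
\item[\rm(a)] if $0<[l]\le\kappa K$, then $|d_l(s)|\ge cr^2$ on $S$;
\item[\rm(b)] if $0<[l]\le L$, then the affine function $d_l$ either is a
constant of modulus at least $1/K$, or has slope of modulus at least $L^{-n-2}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The plane lattice $\Z k+\Z l$ has covolume $K[l]$, which lies in
$[1,\kappa K^2]$. By Minkowski's theorem it contains a vector $l^*=al+a'k\ne0$
with
\[
  |l^*|\le2\sqrt\kappa\,K<K/B\le K(C_0r).
\]
Here $a\ne0$ since $|l^*|<K$, and $|a|\le K/[l]\le K^2$. By the definition of
$K(C_0r)$ we have $|\scprod{l^*}\omega|>C_0r|l^*|$. So~(\ref{eq:C0}) gives
$|a\,d_l(s)|=|\scprod{l^*}{\omega_s}|\ge r$, and we conclude
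with~(\ref{eq:Kbounds}).

(b) We may assume $|l|\le2L$. If $\bar l=t\bar k$, then $d_l=l_0-tk_0$ is a
nonzero rational number with denominator at most $K$. Otherwise the projection
of $\bar l$ on $\bar k^\perp$ has length at least $1/K$, and the slope is
$\scprod{\bar l}v$. For $d=2$ this ends the proof. For $d\ge3$, each of the
$\Ord(L^n)$ vectors $l$ excludes a proportion $\Ord(KL^{-n-2})$ of the unit
vectors of $\bar k^\perp$, so some $v$ remains.
\end{proof}

\section{A continuous family of whiskered tori}\label{sect:tori}

All the changes of variables below are compositions of time-one maps of real
Hamiltonians independent of $I_0$. They preserve $\varphi_0$ and act on the
variables $(\varphi,I)$.

\subsection{The resonant normal form}

We first record a rough averaging lemma. Let $\Y\subset\R^n$ be a bounded open
symmetric convex set containing the ball of radius $r$, and let
$V\subset\{I\in\C^d:|I|\le4r\}$. Put
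\[
  D_t(\Y)=\{(\varphi,I):\ \im\varphi\in t\Y,\ \dist(I,V)<tr^5\}.
\]
For a symmetric set $\Zc\subset\Z^n$, let $g_\Zc$ be the sum of the harmonics of
$g$ with index in $\Zc$.

\begin{lemma}\label{lm:aver}
Assume that $g$ is holomorphic and $|g|\le r^{m-1}$ on $D_4(\Y)$. Assume that
every $l\in\Zc$ satisfies $|l|\le r^{-2}$, and $|\scprod l{\omega(I)}|\ge r^3$
on $D_4(\Y)$. Then there is a symplectic map $\Psi:D_3(\Y)\to D_4(\Y)$ with
$|\Psi-\id|\le\eps$ and
\[
  (I_0+h+g)\circ\Psi=I_0+h+\tilde g,\qquad
  |\tilde g-(g-g_\Zc)|\le r^m\eps,\qquad|\tilde g_\Zc|\le\ee^{-1/r}.
\]
The construction does not depend on $\Y$, and it preserves holomorphic
dependence on parameters.
\end{lemma}

\begin{proof}
Each harmonic of a function on $D_t(\Y)$ is bounded by the supremum of the
function. Hence $|g_\Zc|\le r^{-C}|g|$ in supremum norms. Apply the time-one map of
\[
  \chi=\sum_{l\in\Zc}\frac{g_l(I)\,\ee^{\ii\scprod l\varphi}}{\ii\scprod l{\omega(I)}}\,,
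  \qquad|\chi|\le r^{-C}|g_\Zc|.
\]
By Taylor's formula and Cauchy's estimates, it replaces $g$ by $g-g_\Zc+e$, where
$|e|\le r^{-C}|g|\,|g_\Zc|$ on $D_{t-r}(\Y)$. The new $\Zc$-part is $e_\Zc$, and
it is at most $|g_\Zc|/3$ as long as $|g|\le\eps$. We repeat this step
$\lfloor1/r\rfloor$ times and sum the resulting geometric series.
\end{proof}

We now create a pendulum along the resonance. Let
\[
  q=\scprod k\varphi,\qquad b(I)=\big(\scprod II/r^2\big)^m,\qquad
  H^0=I_0+h+f+\eta\,b(I)(\cos q-1).
\]
The factor $b$ makes the new term belong to $\A$. Near $\gamma^0(S)$ its modulus
lies between two positive constants. We take $V=\gamma^0(S)$ and
\[
  \Y_0=\{|y|<R\},\qquad\Y_1=\{|y|<\rho+1\},\qquad
  \Y_2=\{|y|<R,\ |\scprod ky|<1\}.
\]
Three constants are chosen in this order: $w=w(n,\rho)$ in~(\ref{eq:Wglobal}),
then $A=A(n,\rho)$ in Proposition~\ref{prop:tori}, and then $R\ge4w$ large in
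terms of $A$, $\rho$ and $\kappa$. Only afterwards is $r$ taken small.

\begin{proposition}\label{prop:nf}
There is a symplectic map $\Psi=\id+\Ord(\eps)$, holomorphic on
$D_3(\Y_1)\cup D_3(\Y_2)$, such that on $D_2(\Y_2)$
\begin{gather*}
  H^0\circ\Psi=I_0+N(q,I)+F(\varphi,I),\qquad|F|\le\eta^A,\\
  N=h_1(I)+\eta\,b(I)(\cos q-1)+\Ord(\eta\eps),\qquad h_1=h+\Ord(\eps).
\end{gather*}
\end{proposition}

\begin{proof}
Let $\Zc=\{l:0<[l]\le\kappa K,\ |l|\le r^{-2}\}$. By
Lemma~\ref{lm:divisors}(a), the corresponding divisors are at least
$cr^2-Cr^3\ge r^3$ on $D_4$. Put $g^\zeta=f+\zeta b\,(\cos q-1)$. Since $f$ is a
polynomial, Lemma~\ref{lm:aver} applies to $g^\zeta$ in three cases: on $\Y_0$
for $\zeta=0$, on $\Y_1$ for $\zeta=\eta$, and on $\Y_2$ for all complex
$|\zeta|\le r^m$. Let $\Psi$ be the map for $\zeta=\eta$.

Let $Z^\zeta(q,I)$ be the sum of the harmonics of $\tilde g^\zeta$ with index in
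$\Z k$, that is, its average along the subtorus $\{q=0\}$. By the first case,
$Z^0$ is a function of $I$ up to $\Ord(\ee^{-RK})=\Ord(\eta^2)$. By the third
case, $Z^\zeta-Z^0-\zeta b\,(\cos q-1)$ is $\Ord(r^m\eps)$ for $|\zeta|\le r^m$.
It vanishes at $\zeta=0$, so by Schwarz's lemma it is $\Ord(\eta\eps)$ at
$\zeta=\eta$. This gives the formula for $N=h+Z^\eta$.

The harmonics in $\Zc$ contribute at most $\ee^{-1/r}\le\ee^{-cK^2}$ to $F$. Any
other harmonic $l$ of $F$ has $[l]>\kappa K$ or $|l|>r^{-2}$. On $D_2(\Y_2)$ it
is bounded by
\[
  \exp\Big(-\sup_{y\in\Y_2}\scprod ly\Big)\le\exp\big(-\max(R[l],|l|/K)\big).
\]
These bounds add up to at most $K^C\ee^{-R\kappa K/2}$, which is less than
$\eta^A/2$ if $R$ is large.
\end{proof}

The Hamiltonian $I_0+N$ is integrable. Write $I=(M,p)$, where $M\in\R^{d-1}$ is
the component orthogonal to $\bar k$ and $p$ is the component along $\bar k$.
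Its equations give
\[
  \dot M=0,\qquad\dot q=k_0+\scprod{\bar k}{\partial_IN},\qquad
  \dot p=-|\bar k|\,\partial_qN.
\]
Apply the implicit function theorem to the equations $\dot q/|\bar k|=0$ and
$\partial_qN/\eta=0$. For $M$ within distance $cr^5$ of the projection of
$\gamma^0(S)$, we obtain an equilibrium $(q_*(M),p_*(M))$ with $q_*=\Ord(\eps)$.
Let $J(M)$ be the matrix of the linearized $(q,p)$ equations. For real $M$ it
has real eigenvalues of opposite signs, with modulus comparable to $K\sqrt\eta$.

The frequency $\partial_IN$ at this saddle defines a local diffeomorphism from
the space of $M$ to the resonant hyperplane, $\eps$-close to the one defined by
$h$. So we can replace $M$ by coordinates $(s,y)$, where $y\perp\bar k,v$ and
\[
  (1,\partial_IN)\big|_{q_*(M),p_*(M)}=\omega_s+(0,y).
\]
For $d=2$ there is no variable $y$. Near $q=0$ we also put
\[
  z=(q-q_*(M),\,p-p_*(M)),\qquad\psi=\varphi-q\,k/K^2.
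\]
The variable $\psi$ runs over the subtorus $\{q=0\}$. Its characters
$\ee^{\ii\scprod l\psi}$ are indexed by $\Z^n/\Z k$. We use
representatives~(\ref{eq:repr}), chosen so that opposite classes have opposite
representatives. The sets
\[
  \Tc_s=\{y=0,\ z=0,\ s\text{ fixed}\}=\{q=q_*(s),\ I=\gamma(s)\},\qquad s\in S,
\]
are whiskered tori of $I_0+N$ with frequencies $\omega_s$, and
$\gamma=\gamma^0+\Ord(\eps)$.

\subsection{Wave packets and the linearized equation}

The remainder $F$ breaks the torus $\Tc_s$ when some divisor $d_l(s)$ is too
small. We now show how to cancel this effect at first order. Let $|\cdot|_t$ be
the supremum norm on
\[
  E_t=\{|\im\psi|<wt,\ \ \dist(s,S)<tL^{-3},\ \ |y|,|z|<tL^{-3}\},\qquad t\le2.
\]
Expand a function on $E_t$ as
\[
  g=\sum_l\ee^{\ii\scprod l\psi}
  \Big(g^0_l(s)+\scprod{g^1_l(s)}y+\scprod{g^2_l(s)}z+\Ord(|y|^2+|z|^2)\Big).
\]
Let $\Pi g$ be the sum of the terms $g^0_l,g^1_l,g^2_l$ with $0<[l]\le L$,
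together with the term $g^2_0$. These are the terms of order at most $L$ that
disturb the tori, and $|\Pi g|_t\le L^C|g|_t$. Let $\Dc$ be the derivative along
the flow of $I_0+N$.

\begin{lemma}\label{lm:linear}
Let $1+1/L\le t\le2$ and $t'=t-1/(2L)$. For each bounded holomorphic $g$ on
$E_t$ there are $W\in\A\otimes\C$ and a holomorphic $\chi$ on $E_{t'}$ such that
\[
  \Pi(g+W\circ\Psi-\Dc\chi)=0,\qquad
  \|W\|+|W\circ\Psi|_t+|\chi|_{t'}\le L^C|g|_t.
\]
They depend linearly on $g$, and they are real if $g$ is real.
\end{lemma}

\begin{proof}
\emph{Step 1: the obstructions.} We first try $W=0$ and $\chi=\Pi\chi$. The
coefficients of $\Dc$ do not depend on $\psi$, and $\Dc s=\Dc y=0$. So the
equation splits into the triangular systems
\begin{equation}\label{eq:triang}
  \ii d_l\chi^0_l=g^0_l,\qquad
  \ii d_l\chi^1_l=g^1_l-\beta^1_l\chi^0_l,\qquad
  (\ii d_l+J^\top)\chi^2_l=g^2_l-\beta^2_l\chi^0_l,
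\end{equation}
where $\beta^1_l(s),\beta^2_l(s)$ are holomorphic and bounded by $L^C$. For
$l=0$ only the last equation is present, with $\chi^0_0=0$.

On $E_2$ we have $|\im d_l|\le CL^{-2}$, which is much smaller than the real
parts of the eigenvalues of $J$. Hence $\ii d_l+J^\top$ has an inverse of norm
at most $L^C$.

Let $\Rc$ be the set of $l$ with $0<[l]\le L$ such that $d_l$ has a zero $s_l$
with $\dist(s_l,S)<(t-1/(4L))L^{-3}$. This zero is real. If $0<[l]\le L$ and
$l\notin\Rc$, then $|d_l|\ge L^{-C}$ on $E_{t'}$ by Lemma~\ref{lm:divisors}(b).
If $l\in\Rc$, then~(\ref{eq:triang}) has a holomorphic solution provided
\begin{equation}\label{eq:obstr}
  g^0_l(s_l)=(g^0_l)'(s_l)=0,\qquad g^1_l(s_l)=0.
\end{equation}
By Lemma~\ref{lm:divisors}(b) and the maximum principle, the two divisions by
$d_l$ then cost a factor $L^C$.

For $l\in\Rc$, write $\gamma(s_l)=I_l=(M_l,p_l)$. Restrict $g/b$ to $z=0$, and
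let $e_l(M)$ be its $l$-th Fourier coefficient in $\psi$. Define
\[
  \Ec_l(g)=\big(e_l(M_l),\ |l|^{-1/2}\nabla e_l(M_l)\big)\in\C^d.
\]
Since $b$ does not depend on $\psi$, condition~(\ref{eq:obstr}) says that
$\Ec_l(g)=0$. By Cauchy's estimates,
\begin{equation}\label{eq:data}
  \sum_{l\in\Rc}|\Ec_l(g)|\,\ee^{wt[l]}\le L^C|g|_t.
\end{equation}
It remains to find $W$, with the stated bounds, such that
$\Ec_l(W\circ\Psi)=-\Ec_l(g)$ for all $l\in\Rc$.

\emph{Step 2: the packets.} For $l\in\Rc$ and $1\le j\le d-1$, put
\[
  u_{l,0}=\exp\big(\ii\scprod l\varphi-|l|\scprod{I-I_l}{I-I_l}\big),\qquad
  u_{l,j}=|l|^{1/2}(M-M_l)_j\,u_{l,0}.
\]
We cannot use $u_{l,j}\circ\Psi^{-1}$, which is defined only for $I$ near the
curve $\gamma$. The image under $\Psi$ of the torus $\{I=I_l\}$ is a graph
$I=\Gamma_l(\varphi)$. We replace $\Psi^{-1}$ by its first-order expansion
along this graph:
\[
  \Xi_l(\varphi,I)=\Psi^{-1}(\varphi,\Gamma_l(\varphi))
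   +\partial_I\Psi^{-1}(\varphi,\Gamma_l(\varphi))\,(I-\Gamma_l(\varphi)).
\]
This map is holomorphic for $\im\varphi\in2\Y_1\cup2\Y_2$ and \emph{all}
$I\in\C^d$. For bounded $I$ it equals $\id+\Ord(\eps)$. Define
\[
  W_{l,j}=b\cdot(u_{l,j}\circ\Xi_l).
\]
The norm of $\A$ is bounded by a constant times the supremum over
\[
  \Gc=\{|\im\varphi|<\rho+1,\ \max_i|I_i|<\rho+1\}.
\]
Therefore, for some $w=w(n,\rho)\ge1$, and using~(\ref{eq:repr}),
\begin{equation}\label{eq:Wglobal}
  \|W_{l,j}\|\le L\,\ee^{w|l|}\le L^C\ee^{w[l]}.
\end{equation}

The map $\Xi_l\circ\Psi-\id$ is $\Ord(\eps)$ on $D_1(\Y_2)$, and it vanishes with
its first derivatives on $\{I=I_l\}$. By Schwarz's lemma it is
$\Ord(\eps|I-I_l|^2)$. Composition with $\Xi_l\circ\Psi$ thus changes the
exponent of $u_{l,0}$ by $\Ord(\eps X)$, where $X=|l|\,|I-I_l|^2$. If
$|\im I|\le|l|^{-1/2}$, the Gaussian factor has modulus at most $\ee^{2-X}$.
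Since $(1+X)\,\ee^{-X}(\ee^{\eps X}-1)=\Ord(\eps)$ for $X\ge0$, we obtain
\begin{equation}\label{eq:packet}
  W_{l,j}\circ\Psi=b\cdot\big(u_{l,j}+\ee^{\ii\scprod l\varphi}\,\Ord(\eps)\big)
  \qquad\text{on }D_1(\Y_2)\cap\{|\im I|\le|l|^{-1/2}\}.
\end{equation}
The essential point is that the error is uniform in $l$, although $\eps|l|$ may
be very large. In particular $|W_{l,j}\circ\Psi|_t\le C\ee^{wt[l]}$.

\emph{Step 3: inversion.} On $z=0$ we have
$\ee^{\ii\scprod l\varphi}=\ee^{\ii\scprod l\psi}(1+\Ord(\eps))$,
by~(\ref{eq:repr}) and $q_*=\Ord(\eps)$. We take Fourier coefficients
in~(\ref{eq:packet}) on the strip $|\im\psi|<3w$. For the derivatives in $M$ we
use Cauchy's estimate with radius $c\min(|l|^{-1/2},r^5)$. If
$\mathbf e_0,\dots,\mathbf e_{d-1}$ is the standard basis of $\C^d$, this gives
\[
  \Ec_{l'}(W_{l,j}\circ\Psi)=\delta_{ll'}\,\mathbf e_j
  +\Ord\Big(\eps\,\big(1+|l|/|l'|\big)\,\ee^{-3w[l-l']}\Big),\qquad l,l'\in\Rc.
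\]
By~(\ref{eq:repr}), $|l|/|l'|\le1+K+[l-l']$, and at most $C(x+K)^n$ classes have
$[l]\le x$. Also $[l']-[l]\le[l-l']$ and $t\le2$. Hence, for the norm
$\sum|c_{l,j}|\,\ee^{wt[l]}$, this matrix differs from the identity by an
operator of norm at most $K^C\eps<1/2$.

The required coefficients of $W=\sum c_{l,j}W_{l,j}$ therefore exist and are
unique. By~(\ref{eq:data}) they satisfy $\sum|c_{l,j}|\,\ee^{wt[l]}\le L^C|g|_t$.
The bounds on $W$ follow from~(\ref{eq:Wglobal}) and~(\ref{eq:packet}), since
$t\ge1$. If $g$ is real, uniqueness gives $c_{-l,j}=\overline{c_{l,j}}$, so $W$
is real. Finally we obtain $\chi$ by applying Step~1 to $g+W\circ\Psi$.
\end{proof}

\subsection{The coupling term and the removal of the gaps}

Complete $k$ to a basis $k,k^{(1)},\dots,k^{(d)}$ of $\Z^n$ with
$|k^{(j)}|\le CK$, and put $\theta_j=\scprod{k^{(j)}}\varphi$. Then $(q,\theta)$
are coordinates on $\T^n$. The matrix of this change and its inverse have norm
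at most $K^C$.

The coupling will be concentrated near $q=\pi$ in the normal form coordinates.
Let $G_0=\sin^2(q/2)\circ\Psi^{-1}$, and let $V'$ be the real
$r^5$-neighbourhood of $\gamma^0(S)$. Define
\[
  G(\varphi,I)=(\pi\eta^3)^{-d/2}\int_{V'}G_0(\varphi,u)\,
  \exp\big(-\scprod{I-u}{I-u}/\eta^3\big)\,du.
\]
This function is entire in $I$, and $|G|\le\exp(C\eta^{-3})$ on $\Gc$. Suppose
that $\im\varphi\in\Y_2$ and that $I$ is within complex distance $r^6$ of
$\gamma^0(S)$. Shift the contour by $\ii\im I$ on the ball of radius $r^5/4$
about $\operatorname{Re}I$, and let the shift decrease to zero at radius
$r^5/2$. The part of the integral outside the first ball is
$\Ord(\exp(-cr^{10}/\eta^3))$. Taylor's formula on that ball gives
\begin{equation}\label{eq:G}
  G=G_0+\Ord(r^{-C}\eta^3)=G_0+o(1/Q).
\end{equation}
For parameters $a=(a_1,\dots,a_d)$, with $a_j\in[0,1]^2$, put
\[
  P_a=b\,G^Q\sum_{j=1}^d\scprod{a_j}{(\cos\theta_j,\sin\theta_j)}.
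\]
Then $P_a\in\A$, and $\|\mu P_a\|\le\mu\exp(C\eta^{-5})\le\mu^{1/2}$.

\begin{proposition}\label{prop:tori}
For each $a$ there are $W^a\in\A$ with $\|W^a\|\le\eta^5$, and a smooth real
symplectic map $\Phi^a$ with $|\Phi^a-\id|\le\eta^5$, such that on the real
domain $\dist(I,\gamma(S))<2r^7$,
\begin{equation}\label{eq:final}
  (H^0+\mu P_a+W^a)\circ\Psi\circ\Phi^a=I_0+N+F^a,\qquad\|F^a\|_{C^2}\le\eta^5.
\end{equation}
Moreover, there is a function $\delta^a(M)$ such that:
\begin{itemize}
\item[\rm(a)] on every torus $\Tc_s$, $s\in S$, the function $F^a-\delta^a$ and
its first derivatives are bounded by $\ee^{-L/2}$;
\item[\rm(b)] $\partial_a\delta^a=\Ord(\mu2^{-Q})$ on these tori, and on the
whole domain
\[
  \partial_{a_j}F^a=\mu\,b(I)\sin^{2Q}(q/2)\,
  \big((\cos\theta_j,\sin\theta_j)+o(1)\big)+\Ord(\mu2^{-Q}).
\]
\end{itemize}
\end{proposition}

\begin{proof}
On $E_2$ we have $|G\circ\Psi|\le1/4$, by~(\ref{eq:G}). So
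$F_0=F+\mu P_a\circ\Psi$ satisfies $|F_0|_2\le2\eta^A$, even for complex
parameters with $|a|\le2^Q/\mu$.

We make $L$ steps, always with the same linear operator $\Dc$. Let
$t_\nu=2-\nu/L$ and $\Phi_0=\id$. Suppose that on $E_{t_\nu}$
\[
  (H^0+\mu P_a+W_0+\dots+W_{\nu-1})\circ\Psi\circ\Phi_\nu=I_0+N+F_\nu,
\]
and put $e_\nu=|\Pi F_\nu|_{t_\nu}$. Let $W_\nu,\chi_\nu$ be given by
Lemma~\ref{lm:linear} for $g=\Pi F_\nu$. Let $\Phi_{\nu+1}$ be $\Phi_\nu$
composed on the right with the time-one map of $\chi_\nu$. By Taylor's formula
and Cauchy's estimates, on $E_{t_{\nu+1}}$ we have
\[
  F_{\nu+1}=F_\nu+W_\nu\circ\Psi-\Dc\chi_\nu
  +\Ord\big(L^Ce_\nu\,(|F_\nu|_{t_\nu}+|\Phi_\nu-\id|_{t_\nu})\big).
\]
The sum of the first three terms is annihilated by $\Pi$. The increments of
$F_\nu$ and $\Phi_\nu$ are at most $L^Ce_\nu$. By induction, if $A=A(n,\rho)$ is
large,
\[
  |F_\nu|_{t_\nu}+|\Phi_\nu-\id|_{t_\nu}\le L^C\eta^A,\qquad
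  e_{\nu+1}\le e_\nu/3,
\]
and all the compositions are defined. Hence $e_L\le\ee^{-L}$.

On the real domain, the harmonics of $F_L$ with $[l]>L$ add up to at most
$L^C\ee^{-L}$, and so do their first derivatives on the tori. Thus~(a) holds for
$F_L$, with
\[
  \delta^a=(F_L)^0_0(s)+\scprod{(F_L)^1_0(s)}y.
\]

Put $W^a=\sum_\nu W_\nu$. For real $a$, multiply every $\chi_\nu$ by a fixed
cut-off function that is supported in the real part of $E_1$ and equals $1$ on
that of $E_{1/2}$. Let $\Phi^a$ be the composition of the resulting time-one
maps. It agrees with $\Phi_L$ near the tori, so $F^a=F_L$ there. The quantities
$\|W^a\|$, $\|\Phi^a-\id\|_{C^2}$ and $\|F^a\|_{C^2}$ are at most $L^C\eta^A$,
which is less than $\eta^5$ for large $A$.

The functions $W_\nu$, $\chi_\nu$ and $\delta^a$ are holomorphic in $a$, with
the same bounds, for $|a|\le2^Q/\mu$. By Cauchy's estimate, their derivatives
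at real $a_j\in[0,1]^2$ contribute $\Ord(\mu2^{-Q})$ to~(b). The remaining
contribution to $\partial_aF^a$ is $\mu\,(\partial_aP_a)\circ\Psi\circ\Phi^a$.
By~(\ref{eq:G}), $G\circ\Psi\circ\Phi^a=\sin^2(q/2)+o(1/Q)$. Its $Q$-th power is
$(1+o(1))\sin^{2Q}(q/2)$ where $\sin^2(q/2)\ge1/4$, and it is at most $3^{-Q}$
in modulus elsewhere. The other factors of $P_a$ change by $o(1)$ under
$\Psi\circ\Phi^a$. This proves~(b).
\end{proof}

\section{Lower bounds for the splitting and the escape time}\label{sect:split}

We measure the splitting by minimal actions. In this way we need neither exact
invariant tori nor parameterizations of their whiskers.

\subsection{The splitting potential}

We first extend $N+F^a$ to all $I\in\R^d$. Interpolate, on $4r\le|I|\le5r$,
between $h$ and its Taylor polynomial of degree two. Then add $N+F^a-h$,
multiplied by a cut-off function of $I$ that equals $1$ within distance $r^7$
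of $\gamma(S)$ and vanishes beyond $2r^7$. The result $\Hc(\varphi,I)$ satisfies
\begin{equation}\label{eq:tonelli}
  \partial_I^2\Hc=\Lambda+o(1),\qquad|\partial_\varphi\Hc|\le CK\eta.
\end{equation}
So $\Hc$ is a Tonelli Hamiltonian, periodic in the time $\varphi_0$. Let
$\Lc(\varphi,\xi)$ be its Lagrangian, where $\xi\in\R^d$ is the velocity. All
curves below satisfy $\dot\varphi=(1,\xi)$.

Let $\alpha(s)$ and $\Omega(s)$ be the values on $\Tc_s$ of $N+\delta^a$ and of
$\partial_I(N+\delta^a)$. Since $\delta^a$ depends only on $M$, the vector
$(1,\Omega(s))$ is orthogonal to $k$. The functions $\alpha$ and $\gamma$ have
bounded derivatives. We put $\sigma=\mu^8$ and
\[
  \Lc_s=\Lc-\scprod{\gamma(s)}\xi+\alpha(s)+\sigma.
\]
The Lagrangians $\Lc_s$ all have the same extremals. The constant $\sigma$
penalizes long curves.

Write $x=q-q_*(s)$ and $U=\eta\,b(\gamma(s))(1-\cos x)$. By
Propositions~\ref{prop:nf} and~\ref{prop:tori} and Taylor's formula at $\Tc_s$,
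\begin{align*}
  \Hc(\varphi,\gamma(s))&=\alpha(s)-(1+o(1))\,U+\Ord(\ee^{-L/2}),\\
  \partial_I\Hc(\varphi,\gamma(s))&=\Omega(s)
   +\Ord\big(r^{-C}\eta\,|\sin(x/2)|+\ee^{-L/2}\big).
\end{align*}
We have $\ee^{-L/2}=o(\sigma)$, and the square of the last error is
$o(U+\sigma)$. Taking the Legendre transform and using~(\ref{eq:tonelli}), we get
\begin{equation}\label{eq:lagr}
  \Lc_s=(1+o(1))\Big(\tfrac12\scprod{\Lambda^{-1}(\xi-\Omega(s))}{\xi-\Omega(s)}
  +U+\sigma\Big).
\end{equation}

We work on the covering $(q,\theta)\in\R\times\T^d$. Among curves of arbitrary
duration, define the following least values of the action $\int\Lc_s\,dt$:
\begin{itemize}
\item $u^-_s(\theta)$, from the point $(-\pi,\theta)$ to the torus $\{x=0\}$;
\item $u^+_s(\theta)$, from the torus $\{x=0\}$ to the point $(\pi,\theta)$;
\item $u_s(\theta,\theta')$, from $(-\pi,\theta)$ to $(\pi,\theta')$.
\end{itemize}
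The sum $u^+_s+u^-_s$ plays the role of the splitting potential of $\Tc_s$.
By~(\ref{eq:lagr}), a bound on the action bounds the duration from above and
from below. So Tonelli's theorem applies: the least values are attained by
orbits, and they are lower semicontinuous in the endpoints.

\begin{lemma}\label{lm:decouple}
$0\le u_s(\theta,\theta')-u^-_s(\theta)-u^+_s(\theta')\le K^C\mu^4$.
\end{lemma}

\begin{proof}
The first inequality holds because every curve from $q=-\pi$ to $q=\pi$ meets
$\{x=0\}$. For the second, we join any two points of $\{x=0\}$ inside this
torus. They have lifts whose difference is $\sigma^{-1/2}(1,\Omega(s))+\Delta$,
with $\Delta\perp k$ and $|\Delta|\le K^C$. The straight segment between the
lifts has duration $\sigma^{-1/2}+\Ord(K^C)$ and velocity
$\Omega(s)+\Ord(K^C\sigma^{1/2})$. By~(\ref{eq:lagr}) its action is at most
$K^C\sigma^{1/2}$.
\end{proof}

Put $\Lambda_k=\scprod{\Lambda\bar k}{\bar k}$ and
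$\lambda=(\eta\,b(\gamma(s))\Lambda_k)^{1/2}$, which is comparable to
$K\sqrt\eta$. A prime denotes the derivative with respect to the slow time
$\hat t=\lambda t$.

\begin{lemma}\label{lm:shape}
Every minimizer for $u^\pm_s$ or $u_s$ has action at most $1$, and satisfies at
all times
\[
  |I-\gamma(s)|\le C\sqrt\eta,\qquad x'=2|\sin(x/2)|+o(1).
\]
The minimizers for $u^\pm_s$ have duration at most $L$.
\end{lemma}

\begin{proof}
We have $\dot x=\scprod{\bar k}{\xi-\Omega(s)}$. So the quadratic term
in~(\ref{eq:lagr}) is at least $\dot x^2/(2\Lambda_k)$, with equality when
$\xi-\Omega(s)$ is parallel to $\Lambda\bar k$. Measured in units of
$\lambda/\Lambda_k$, the action is therefore at least $1-o(1)$ times
\[
  \int\big(\tfrac12x'^2+1-\cos x\big)\,d\hat t
  =\tfrac12\int\big(x'-2|\sin(x/2)|\big)^2d\hat t+\int2|\sin(x/2)|\,dx.
\]
The last integral equals $4+o(1)$ for $u^\pm_s$, and $8+o(1)$ for $u_s$. A
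truncated separatrix of the pendulum, with $\xi-\Omega(s)$ parallel to
$\Lambda\bar k$, shows that $u^\pm_s\le4+o(1)$ in these units. Then
$u_s\le8+o(1)$ by Lemma~\ref{lm:decouple}. Hence every minimizer satisfies
\begin{equation}\label{eq:L2}
  \int\big(x'-2|\sin(x/2)|\big)^2d\hat t=o(1),\qquad
  \int|\xi-\Omega(s)|^2d\hat t\le C\eta,
\end{equation}
and its duration in slow time is at least a positive constant.

By~(\ref{eq:tonelli}), $|I'|\le C\sqrt\eta$ and
$|I-\gamma(s)|\le C|\xi-\Omega(s)|+o(\sqrt\eta)$. The second bound
in~(\ref{eq:L2}) now gives $|I-\gamma(s)|\le C\sqrt\eta$ at all times. It follows
that
\[
  x'=\lambda^{-1}\big(k_0+\scprod{\bar k}{\nabla h_1(I)}\big)+o(1),
\]
where the first term is bounded and has bounded derivative in $\hat t$. So the
first bound in~(\ref{eq:L2}) gives the pointwise formula for $x'$. In
particular $x$ increases wherever it is not close to $2\pi\Z$.

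For a minimizer of $u^-_s$ this shows that $-\pi-o(1)\le x\le o(1)$. Let
$Y(\hat t)$ be the action that remains after time $\hat t$, in the same units.
Comparison with a curve that reaches $x=0$ linearly in one unit of slow time
gives $Y\le C(x^2+\sigma/\eta)$. On the other hand,~(\ref{eq:lagr}) gives
$-Y'\ge c(x^2+\sigma/\eta)$. Thus $Y'\le-c(Y+\sigma)$, and $Y$ reaches $0$ within
a slow time $C\ln(1/\sigma)$. The duration is at most
$C\eta^{-6}/\lambda\le L$. The case of $u^+_s$ is symmetric.
\end{proof}

\subsection{Dependence of the splitting on the parameters}

We do not know the splitting for $a=0$. But its variation with $a$ is given by
a Melnikov integral that we can compute.

\begin{lemma}\label{lm:melnikov}
There is a number $\nu_s\ge\mu\eta$, independent of $a$ and $\theta$, with the
following property. If $a$ and $\tilde a$ differ only in the component $a_j$, then
\[
  u^\pm_s(\theta;\tilde a)-u^\pm_s(\theta;a)
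  =-\nu_s\Big(\scprod{\tilde a_j-a_j}{(\cos\theta_j,\sin\theta_j)}
   +o(1)\,|\tilde a_j-a_j|\Big).
\]
\end{lemma}

\begin{proof}
Take a minimizer for the parameter $a$. The endpoint conditions do not depend
on the parameter, so we can use it as a test curve for $\tilde a$. We have
$\partial_a\Lc_s=-\partial_a\Hc+\partial_a\alpha$. For all intermediate
parameters, the momentum of the curve is within $C\sqrt\eta$ of $\gamma(s)$, so
Proposition~\ref{prop:tori}(b) applies.

Where $\pi-|q|>Q^{-1/3}$, we have $\sin^{2Q}(q/2)\le\exp(-cQ^{1/3})$. Since the
duration is at most $L$, these times contribute $o(\mu\eta)$ to
$\int\partial_{a_j}\Lc_s\,dt$, and so do the terms $\Ord(\mu2^{-Q})$.

By Lemma~\ref{lm:shape}, the remaining times form a single interval, adjacent
to the endpoint $(\pm\pi,\theta)$. On it $\dot q=(2+o(1))\lambda$. Its length is
$\Ord(\eta^{1/6})$, so $\theta_j$ varies by $o(1)$ along it. Consequently
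\[
  \int\partial_{a_j}\Lc_s\,dt=-\nu_s\big((\cos\theta_j,\sin\theta_j)+o(1)\big),
  \qquad
  \nu_s=\frac{\mu\,b(\gamma(s))}{2\lambda}\int_0^\pi\sin^{2Q}(q/2)\,dq.
\]
The last integral is comparable to $Q^{-1/2}$, so
$\nu_s\ge c\mu\sqrt\eta/K\ge\mu\eta$. This proves the inequality $\le$ in the
statement. The opposite one follows by exchanging $a$ and $\tilde a$.
\end{proof}

Divide $S$ by points $s_0<s_1<\dots<s_{i_*}$, including its endpoints, with
\[
  s_i-s_{i-1}\le\eta\mu^3,\qquad i_*\le(\eta\mu^3)^{-1}.
\]
The splitting potential between two consecutive tori is
$\Sc_i=u^+_{s_{i-1}}+u^-_{s_i}$. We regard it as a periodic function on $\R^d$.

\begin{proposition}\label{prop:split}
There is a parameter $a$ with the following property. For every
$1\le i\le i_*$ there is a closed cube $\mathcal Q_i\subset\R^d$, of side $2\pi$
and parallel to the axes, such that
\[
  \Sc_i\ge\min\Sc_i+\mu^3\qquad\text{on }\partial\mathcal Q_i.
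\]
\end{proposition}

\begin{proof}
Let $m_{ij}(\vartheta)$ be the minimum of $\Sc_i$ on the hyperplane
$\{\theta_j=\vartheta\}$, and put
\[
  Z_{ij}(a)=\big(m_{ij}(0)-m_{ij}(\pi),\ m_{ij}(\pi/2)-m_{ij}(-\pi/2)\big)\in\R^2.
\]
The main term in Lemma~\ref{lm:melnikov} is constant on each of these
hyperplanes. So, if only $a_j$ varies,
\[
  Z_{ij}(\tilde a)-Z_{ij}(a)=-2(\nu_{s_{i-1}}+\nu_{s_i})
  \big(\tilde a_j-a_j+o(1)\,|\tilde a_j-a_j|\big).
\]
With the other components fixed, the set of $a_j$ for which $|Z_{ij}|\le2\mu^3$
therefore has diameter at most $4\mu^2/\eta$, and area at most $C\mu^4/\eta^2$.
By Fubini's theorem, the union of these exceptional sets over all $i$ and $j$
has measure at most $C\mu/\eta^3<1$. Choose $a$ outside this union.

Then, for each $i$ and $j$, one of the four values $m_{ij}(\vartheta)$ exceeds
another by at least $\mu^3$. So $\Sc_i\ge\min\Sc_i+\mu^3$ on some hyperplane
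$\{\theta_j=\vartheta_{ij}\}$. Take
$\mathcal Q_i=\prod_j[\vartheta_{ij},\vartheta_{ij}+2\pi]$.
\end{proof}

\subsection{The transition chain and the escape time}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Fix $a$ as in Proposition~\ref{prop:split}, and put
\[
  \tilde f=f+\eta\,b\,(\cos q-1)+\mu P_a+W^a.
\]
Then $\|\tilde f-f\|\le Cr^{-2m}\ee^{\rho K}\eta+\mu^{1/2}+\eta^5\le\ee^{-K}$.

Let $c_i=(-\alpha(s_i),\gamma(s_i))\in\R^n$, so that
$\Lc_{s_i}=\Lc-\scprod{c_i}{\dot\varphi}+\sigma$. For $\theta\in\R^d$, let
$\varphi(\theta)\in\R^n$ be the point with coordinates $(\pi,\theta)$. Fix
$\theta^0=\theta^{i_*+1}=0$, and minimize
\begin{equation}\label{eq:chain}
  \sum_{i=0}^{i_*}u_{s_i}(\theta^i,\theta^{i+1})
  +\sum_{i=1}^{i_*}\scprod{c_{i-1}-c_i}{\varphi(\theta^i)}
\end{equation}
over $\theta^i\in\mathcal Q_i$, $1\le i\le i_*$. The minimum exists by lower
semicontinuity.

Suppose that some $\theta^i$ lies on $\partial\mathcal Q_i$. Replace it by a
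minimum point of $\Sc_i$ in $\mathcal Q_i$. By Lemma~\ref{lm:decouple} and
Proposition~\ref{prop:split}, this decreases~(\ref{eq:chain}) by at least
\[
  \mu^3-K^C\mu^4-K^C\eta\mu^3>0,
\]
which is impossible. So every $\theta^i$ is an interior point.

Concatenate the minimizers for the terms $u_{s_i}(\theta^i,\theta^{i+1})$ to get
a curve in $\T^n$. By Lemma~\ref{lm:shape}, $\dot q>0$ on both sides of each
junction. Hence any small variation of the curve, supported near a junction,
crosses $q=\pi$ at a nearby point of $\mathcal Q_i$, and is a competitor
in~(\ref{eq:chain}). Under this variation, the second sum in~(\ref{eq:chain})
cancels the change in the integrals of the terms $\scprod{c_i}{\dot\varphi}$,
and the total duration does not change. So the curve is an extremal of $\Lc$
across the junction. Its momentum is then continuous, and it is an orbit of $\Hc$.

By Lemma~\ref{lm:shape}, this orbit stays within $C\sqrt\eta$ of $\gamma(S)$,
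where $\Hc=N+F^a$. By~(\ref{eq:final}), its image under $\Psi\circ\Phi^a$ is an
orbit of $I_0+h+\tilde f$. Replacing $v$ by $-v$ if necessary, we may assume
$|\gamma^0(s_0)|=r/2$. Then this orbit starts with $|I|=r/2+o(r)$ and ends with
$|I|=3r+o(r)$.

Each of its $i_*+1$ pieces has action at most $1$, so by~(\ref{eq:lagr}) it has
duration at most $2/\sigma$. The total time is at most
\[
  \mu^{-12}=\exp\big(12\,\ee^{30(\rho+1)K}\big)<\exp\exp\big(31(\rho+1)K\big).
  \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(b) Sequences with the required property exist by Lemma~\ref{lm:scales}. Given
one, let $\mathcal U_j$ be the set of $f\in\A$ that satisfy the inequality
in~(b) for the index $j$. It is open, because finite pieces of orbit depend
continuously on $f$. By Proposition~\ref{prop:main}, for every $j_0$ the closure
of $\bigcup_{j\ge j_0}\mathcal U_j$ contains all polynomials, so this union is
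dense. Baire's theorem gives the result.

(a) We use Nekhoroshev's theorem in the form of \cite[Theorem~1]{Poschel}. Let
$h_1$ have a uniformly bounded and positive definite Hessian, so that $I_0+h_1$
is quasi-convex. Let $F$ be holomorphic, with $|F|\le\beta r^2$, on a fixed
complex strip in the angles and on the complex $r$-neighbourhood of a real set
of actions. If $\beta$ is small, the orbits of $I_0+h_1+F$ that start over this
set satisfy
\[
  |I(t)-I(0)|\le Cr\beta^{1/2n}\qquad\text{for }|t|\le c\exp(c\beta^{-1/2n}),
\]
with constants independent of $r$.

Let $f\in\A$ and $K_1=K(C_0r)$. We apply Lemma~\ref{lm:aver} to $g=f$, with
$V=\{|I|\le4r\}$, $\Y=\{|y|<\rho/4\}$ and $\Zc=\{0<|l|<K_1\}$.
By~(\ref{eq:C0}) the divisors are at least $r$. On $D_2(\Y)$ we obtain a
Hamiltonian $I_0+h_1+F$ with $h_1=h+\Ord(\eps)$ and
\[
  |F|\le\ee^{-1/r}+\eps\sum_{|l|\ge K_1}\ee^{-\rho|l|/4}\le r^2\ee^{-\rho K_1/8}.
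\]
Apply the theorem with $\beta=\ee^{-\rho K_1/8}$ over the real ball $|I|\le2r$.
Since $|\Psi-\id|\le\eps$, this gives~(a) for small $r$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exp}]
The lower bounds follow from Theorem~\ref{thm:main}(a), together with
(\ref{eq:Kbounds}) and~(\ref{eq:Kliminf}).

For the first upper bound, take radii $r_*$ along which the lower limit
in~(\ref{eq:Kliminf}) is attained. For fixed $\delta$, let $r_j$ be the
corresponding radii given by Lemma~\ref{lm:scales}. They satisfy
$K(r_j/C_0)\le K(r_*)$ and $r_j\le r_*^{1-\delta}$. By
Theorem~\ref{thm:main}(b), for generic $f$ the first lower limit in the
corollary is at most $1/((1-\delta)(\tau(\omega)+1))$. It remains to intersect
these generic sets over a sequence $\delta\to0$.

For the second upper bound, choose $k_j$ with $|k_j|\to\infty$ and
$|\scprod{k_j}\omega|\le C_1|k_j|^{-\tau}$, and put
$r_j=C_0C_1|k_j|^{-\tau-1}$. Then $K(r_j/C_0)\le|k_j|\le Cr_j^{-1/(\tau+1)}$.
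By~(\ref{eq:Kbounds}) the ratio $K(r_j/C_0)/K(C_0r_j)$ is bounded, so
Theorem~\ref{thm:main}(b) applies to this sequence.
\end{proof}

\end{document}
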